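\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\Gmh}{\widehat{\mathbb{G}}_m}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\gothg}{\mathfrak{g}}
\newcommand{\gothp}{\mathfrak{p}}
\newcommand{\gothU}{\mathfrak{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ig}{\mathrm{Ig}}
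\newcommand{\der}{\mathrm{der}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isog}{Isog}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Isogeny classes on the ordinary locus of Shimura varieties mod $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a component of the ordinary locus of a mod $p$ Shimura variety of Hodge type with $\QQ$-simple adjoint group, and let $x$ be a geometric point of $X$ not defined over $\overline\FF_p$. We prove a characteristic $p$ form of the Andr\'e--Pink--Zannier conjecture for the full isogeny class of $x$, inseparable isogenies included. Namely, a subvariety with big monodromy that meets this class densely is a point, the closure of a Frobenius orbit, or $X$. As a consequence, an ordinary principally polarized abelian variety of dimension at least $4$ with big monodromy is isogenous to only finitely many Jacobians, up to Frobenius twists.
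\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Andr\'e--Pink--Zannier conjecture \cite{Andre, Pink} predicts that a subvariety of a Shimura variety which meets an isogeny class in a Zariski dense set is weakly special. In characteristic zero, it is a theorem of Richard and Yafaev \cite{RY} for Shimura varieties of abelian type. In characteristic $p$ the statement has to be changed, because every point is isogenous to all of its Frobenius twists. This paper treats the ordinary locus, with no restriction on the degrees of the isogenies.

Let $k=\overline\FF_p$. Let $(G,\mathcal D)$ be a Shimura datum of Hodge type such that $G^{\ad}$ is $\QQ$-simple, and fix a level which is hyperspecial at $p>2$. Let $X$ be a connected component of the ordinary locus of the special fiber over $k$; see \S\ref{S:ordinary locus} for details. The basic examples are the Hilbert and the Siegel modular varieties, and for the latter we also allow $p=2$. The variety $X$ and its universal abelian scheme $A$ descend to a finite field $\FF_q$. We write $\Fr\colon X\to X$ for the corresponding Frobenius endomorphism.

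Let $K$ be an algebraically closed extension of $k$. For $x\in X(K)$, we put
\[
\Isog(x):=\{y\in X(K)\;|\; A_y \textrm{ is isogenous to } A_x\}.
\]
This set is a union of \emph{Frobenius orbits} $\{\Fr^e(y)\,|\, e\in\ZZ\}$. Let $\Loc(y)$ denote the smallest closed $k$-subvariety of $X$ containing $y$. A power of $\Fr$ preserves $\Loc(y)$. So for $y\notin X(k)$, the variety $\Loc(y)_K$ contains infinitely many points isogenous to $y$, although it is usually not weakly special.

Fix a prime $\ell\neq p$. We say that $y$ has \emph{big monodromy} if the Zariski closure of the image of $\Gal_{k(y)}$ in $\GL(V_\ell A_y)$ contains $G^{\der}_{\QQ_\ell}$. An irreducible subvariety of $X_K$ has big monodromy if its generic point does. This holds as soon as it contains one point with big monodromy. Our main result says that, for such subvarieties, Frobenius orbits are the only new phenomenon in characteristic $p$.

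\begin{theorem}\label{T:main}
Let $x\in X(K)$ be a point which is not defined over $k$.
\begin{enumerate}
\item Let $V\subseteq X_K$ be an irreducible closed subvariety with big monodromy, such that $V\cap\Isog(x)$ is Zariski dense in $V$. Then $V$ is a point, or $V=\Loc(y)_K$ for some $y\in\Isog(x)$, or $V=X_K$.
\item If $x$ has big monodromy, then every proper closed subset of $X_K$ meets only finitely many of the Frobenius orbits in $\Isog(x)$.
\end{enumerate}
\end{theorem}

Both parts follow from one statement about limits of isogenous points, Theorem~\ref{T:limit}.

\begin{remark}
\begin{enumerate}
\item The closest earlier result is due to Lam and Shankar \cite{LS}. They prove the characteristic $p$ conjecture for the prime-to-$p$ Hecke orbit of an ordinary point with big monodromy over a function field. Theorem~\ref{T:main} allows all isogenies, and part (1) puts no condition on the monodromy of $x$. For instance, $A_x$ may be a power of an elliptic curve.

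\item Isogenies of degree divisible by $p$ behave differently from the others. An infinite subset of $\Isog(x)$ may be rational over $k(x)$, so that there are no large Galois orbits to work with. This can happen even for a subset containing at most one point of each Frobenius orbit; see Corollary~\ref{C:partial Frobenius}.

\item The varieties $\Loc(y)_K$ are analogous to the Frobenius orbits in the Mordell--Lang theorem of Moosa and Scanlon \cite{MS}.

\item We do not prove the conjecture in complete generality. Our method does not cover non-ordinary points, nor points defined over $k$. A subvariety without big monodromy is expected to lie in a smaller Shimura variety, and we do not address this question.
\end{enumerate}
\end{remark}

\subsection{Two applications}
Shankar and Tsimerman \cite{ST} showed that there exist abelian varieties over global function fields which are not isogenous to any Jacobian. We obtain a finiteness statement for every ordinary abelian variety with big monodromy.

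\begin{cor}\label{C:Jacobians}
Let $p$ be any prime, and let $A_0$ be an ordinary principally polarized abelian variety over $K$ of dimension $g\geq 4$ with big monodromy. Up to the twists $C\mapsto C^{(p^m)}$ with $m\in\ZZ$, there are only finitely many smooth projective curves $C$ over $K$ whose Jacobian is isogenous to $A_0$.
\end{cor}

Next, let $X$ come from the Hilbert modular variety of a totally real field $F$ in which $p>2$ is unramified. The Frobenius is then a product of partial Frobenius maps indexed by the primes $\gothp\,|\,p$; see e.g.\ \cite[\S 2]{AHS} for surfaces.

\begin{cor}\label{C:partial Frobenius}
Let $\Phi\colon X\to X$ be a product of partial Frobenius maps, sending $A$ to $A/\prod_{\gothp}A[\gothp^{a_\gothp}]^\circ$, where the integers $a_\gothp\geq 0$ are not all equal. If $x\in X(K)$ has big monodromy, then every infinite subset of $\{\Phi^n(x)\,|\,n\geq 0\}$ is Zariski dense in $X_K$.
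\end{cor}

This is the strongest form of the dynamical Mordell--Lang property for these orbits. It also gives the Zariski dense orbits predicted by the conjecture of Ghioca and Saleh \cite{GS}.

\subsection{Overview of the proof of Theorem~\ref{T:main}}
The Serre--Tate formal torus $\TT=\Lambda\otimes\Gmh$ acts on the Igusa tower $\tilde X$ over $X$. Regard $x$ as the generic point of a subvariety $B$, and move it infinitesimally inside $B$. If its Serre--Tate coordinate moves by $\theta$, then that of an isogenous point $y$ moves by $u_y(\theta)$, where $u_y$ is a $\QQ_p$-linear map determined by the isogeny. The maps $u_y$ are unbounded. However, replacing $x$ by $\Fr(x)$ divides $u_y$ by $q$. So we may rescale them into a compact set not containing $0$, and pass to a limit $u\neq 0$. The limit is in general not invertible, and comes from no isogeny. Still, the Zariski closure $Z$ of the rescaled pairs is stable under the infinitesimal motion defined by $u$.

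We then let the monodromy group of $Z$ act. Unless the points $y$ lie in one Frobenius orbit, this group moves $u$, so $Z$ is also stable under the motion defined by some $u'\neq u$. Going forward along $u$ and back along $u'$ fixes the first coordinate and translates the second. Hence $Z$ is stable under a nontrivial subtorus of $\TT$. A second use of the same argument shows that the orbits of this subtorus are Zariski dense.

The comparison of a formal leaf with its Zariski closure goes back to Ax \cite{Ax}, and was combined with monodromy groups in \cite{BCFN}. The use of Hasse derivations in place of derivations is familiar from the Mordell--Lang conjecture in characteristic $p$ \cite{Hrushovski}. The link between $p$-adic monodromy and Serre--Tate subtori is due to Chai \cite{Chai}. We rely on it in the form established by D'Addezio and van Hoften \cite{DAddezio2, DvH, vH}.

\begin{example}
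Let $X$ come from a Hilbert modular surface with $p$ split, so that $\Lambda=\ZZ_p^2$, and let $y_n=\Phi_1^n(x)$ for the first partial Frobenius $\Phi_1$. Then $u_{y_n}=\big(\begin{smallmatrix}p^n&0\\0&1\end{smallmatrix}\big)$, and the limit is $u=\big(\begin{smallmatrix}0&0\\0&1\end{smallmatrix}\big)$. The first step above produces the subtorus $1\times\Gmh$, and the second step shows that its orbits are dense.
\end{example}

\subsection*{Structure of the paper}
Section 2 collects what we need about Igusa towers and monodromy. In Section 3, we introduce the infinitesimal motions and attach one to each isogeny. In Section 4, we state the key Theorem~\ref{T:key}, and deduce from it Theorem~\ref{T:main} and the corollaries. Section 5 is devoted to the proof of Theorem~\ref{T:key}. The appendix recalls the construction of the torus action.

\subsection{Notation}
Schemes and fields are over $k$ unless otherwise stated, and $\Omega$ denotes an algebraically closed field. For a scheme $Y$ and $y\in Y(\Omega)$, we write $k(y)$ for the residue field of the image of $y$, and $\Loc(y)$ for its reduced closure. If $Y$ is an irreducible variety and $E\subseteq\Omega$ is a subfield, then $y$ is \emph{generic in $Y$ over $E$} if it lies on no proper closed subset of $Y_E$. A point of a covering of $Y$ and its image in $Y$ are often denoted by the same letter.

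A \emph{test ring} $(R,I)$ is a $k$-algebra $R$ with a nilpotent ideal $I$. Constructions on test rings are extended to power series rings by passing to the limit. For a finite free $\ZZ_p$-module $N$, the formal torus $N\otimes\Gmh$ has points $N\otimes_{\ZZ_p}(1+I)$ and character group $\Hom(N,\ZZ_p)$. Its subtori correspond to the direct summands of $N$. We put $N_\QQ=N\otimes\QQ$.

\section{Igusa towers and monodromy}

\subsection{The ordinary locus}\label{S:ordinary locus}
We take a sufficiently small level away from $p$, and a symplectic embedding with a lattice which is self-dual at $p$. Let $\calA$ be the corresponding moduli scheme over $k$ of ordinary $g$-dimensional abelian varieties with a prime-to-$p$ polarization and a level structure. Kisin's integral canonical model \cite{Kisin1} gives a smooth ordinary locus, finite over $\calA$. We assume that it is non-empty, and $X$ is one of its connected components. The tower at $\ell$ gives a representation $\rho\colon\pi_1(X_{\FF_q})\to G(\QQ_\ell)$ inducing the one on $V_\ell A$. We use two facts.
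\begin{itemize}
\item[(N)] For $w\in X(k)$, the formal completion $\hat X_w$ maps isomorphically onto a formal subtorus of the Serre--Tate torus $\hat\calA_w$ \cite{Noot, SZ}.
\item[(K)] For $w\in X(\FF_{q^n})$, a positive power of $\rho(\mathrm{Frob}_w)$ is conjugate in $G(\overline\QQ_\ell)$ to an element of $G(\QQ)$ \cite[Corollary~2.3.1]{Kisin2}.
\end{itemize}
In the Siegel case (N) is trivial and (K) will not be needed.

The identity component of a geometric $\ell$-adic monodromy group of an abelian scheme is semisimple \cite[1.3.9 and 3.4.12]{Deligne}. For a point $y$ of $X$, it is therefore contained in $G^\der$, and $y$ has big monodromy if and only if it has dimension $\dim G^{\der}$. So big monodromy is invariant under isogeny, and may be tested over any finitely generated extension of $k(y)$. If $\Loc(y)$ contains a point with big monodromy, then $y$ has big monodromy, as one sees on the normalization of $\Loc(y)$.

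\begin{lemma}\label{L:descent}
Let $\Omega_0\subseteq\Omega$ be an algebraically closed subfield and $y\in X(\Omega)$. If $A_y$ is isogenous to an abelian variety defined over $\Omega_0$, then $y\in X(\Omega_0)$.
\end{lemma}
\begin{proof}
A finite subgroup scheme of an ordinary abelian variety over $\Omega$ is the product of an \'etale group and a multiplicative group. It is thus defined over $\Omega_0$ if the abelian variety is. So $A_y$ descends to $\Omega_0$, and then so do its polarization and level structure. We conclude because $X\to\calA$ is finite.
\end{proof}

The next proposition is the only place where we use that $G^\ad$ is $\QQ$-simple.

\begin{prop}\label{P:l-adic}
Let $\Omega_0\subseteq\Omega$ be an algebraically closed subfield, and let $y\in X(\Omega)$ be a point with big monodromy which is not in $X(\Omega_0)$. Then the Zariski closure of $\rho(\Gal_{\Omega_0(y)})$ contains $G^\der_{\QQ_\ell}$.
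\end{prop}
\begin{proof}
The Lie algebra $\gothg=\Lie G^\ad$ is absolutely simple over a number field $F_0$. So $\gothg\otimes\overline\QQ_\ell=\bigoplus_\tau\gothg_\tau$, with one simple factor for each $\tau\colon F_0\to\overline\QQ_\ell$.

We first claim that \emph{if $Y\subseteq X$ is a smooth connected locally closed subvariety of positive dimension, then $\pi_1(Y)$ acts nontrivially on every $\gothg_\tau$}. Suppose that it acts trivially on one $\gothg_\tau$. We show that $\rho(\pi_1(Y))$ is finite, which is clear if $F_0=\QQ$. Enlarge $q$ so that $Y$ is defined over $\FF_q$ and has a rational point $w_0$. For $w\in Y(\FF_{q^n})$, the elements $\mathrm{Frob}_w$ and $\mathrm{Frob}_{w_0}^n$ act in the same way on $\gothg_\tau$. By (K), their $m$-th powers are conjugate to elements of $G(\QQ)$ for some $m>0$. The $F_0$-linear characteristic polynomials of these two elements on $\gothg$ have the same image under $\tau$, so they are equal. Hence the eigenvalues of $\mathrm{Frob}_w$ and $\mathrm{Frob}_{w_0}^n$ on $\gothg\otimes\QQ_\ell$ agree up to roots of unity. These roots of unity have bounded degree over $\QQ_\ell$, so they are killed by an integer $m_0$ independent of $w$. By the Chebotarev density theorem,
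\[
\Tr(\gamma^{m_0}\,|\,\gothg\otimes\QQ_\ell)=\Tr(\mathrm{Frob}_{w_0}^{m_0\deg\gamma}\,|\,\gothg\otimes\QQ_\ell)\qquad\textrm{for all }\gamma\in\pi_1(Y_{\FF_q}).
\]
Thus $\Tr(\gamma^{m_0})=\dim\gothg$ on the Zariski closure of $\rho(\pi_1(Y))$. The semisimple identity component of this group then contains no nontrivial torus, and $\rho(\pi_1(Y))$ is finite.

All $\ell$-power torsion points of $A$ are now rational over one finite extension of $k(Y)$. By the Lang--N\'eron theorem, $A$ is isogenous over this extension to a constant abelian variety. This contradicts Lemma~\ref{L:descent}, and proves the claim.

The smooth locus of the closure of $y$ in $X_{\Omega_0}$ spreads out to a locally closed subscheme $\calY\subseteq X\times S$, where $S$ is a smooth connected variety with $k(S)\subseteq\Omega_0$. We may assume that $\calY\to S$ is smooth with geometrically connected fibers of positive dimension. The group $\Delta=\rho(\Gal_{\Omega_0(y)})$ is the monodromy group of the geometric generic fiber. It is normal in $\rho(\Gal_{k(\calY)})$, whose Zariski closure contains $G^\der$. So if the proposition fails, the image of $\Delta$ in the adjoint group of some $\gothg_\tau$ is finite and normal, hence trivial. Let $S'$ be the normalization of $S$ in $\overline{k(S)}$. Since $\calY\times_SS'$ is normal and integral, the local system attached to $\gothg_\tau$ is constant on it, and therefore on each closed fiber of $\calY\to S$. This contradicts the claim.
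\end{proof}

\subsection{The Igusa tower}
For an ordinary abelian scheme, let $T_pA$ denote the Tate module of the \'etale quotient of $A[p^\infty]$. Let $\Ig\to\calA$ be the pro-\'etale $\GL_g(\ZZ_p)$-torsor of isomorphisms $T_pA\cong\ZZ_p^g$. Let $\Sym_g\subseteq \mathrm M_g(\ZZ_p)$ be the module of symmetric bilinear forms on $\ZZ_p^g$, with its natural action of $\GL_g(\ZZ_p)$, and put $\TT_g=\Sym_g\otimes\Gmh$. The following relative form of Serre--Tate theory is known; see \cite{Howe} for $g=1$. We recall the proof in the appendix.

\begin{prop}\label{P:action}
For each test ring $(R,I)$, the group $\TT_g(I)$ acts simply transitively on each non-empty fiber of $\Ig(R)\to\Ig(R/I)$. The action is functorial in $(R,I)$ and $\GL_g(\ZZ_p)$-equivariant. If $R$ is a local Artinian $\Omega$-algebra with residue field $\Omega$ and $y\in\Ig(\Omega)$, then $\zeta\cdot y$ is the deformation of $y$ with Serre--Tate parameter $\zeta$.
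\end{prop}

\subsection{The torus of a subvariety}\label{S:torus}
Let $Y$ be a smooth connected variety over $\calA$, and let $\tilde Y$ be a connected component of $Y\times_\calA\Ig$. It is an integral scheme. If $b,b'\in\tilde Y(R)$ are congruent modulo $I$, their images in $\Ig(R)$ differ by a unique element of $\TT_g(I)$. Let $\Lambda_Y\subseteq\Sym_g$ be the annihilator of the characters that kill all these elements, and put $\TT_Y=\Lambda_Y\otimes\Gmh$.

On an open subset with \'etale coordinates $t=(t_1,\dots,t_s)$, and for $\ep\in I^{\oplus s}$, let $b+\ep$ be the unique point congruent to $b$ with coordinates $t(b)+\ep$. We define $\theta(b,\ep)$ by the equality
\begin{equation}\label{E:theta}
b+\ep=\theta(b,\ep)\cdot b\qquad\textrm{in }\Ig(R).
\end{equation}
For a character $\chi$, the expression $\chi(\theta(b,\ep))-1$ is a power series in $\ep$ whose coefficients are functions on $\tilde Y$. In particular, the characters that kill $\theta$ form a saturated submodule, and $\theta$ takes values in $\TT_Y$. We record two consequences.
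\begin{itemize}
\item[(i)] If $b\in\tilde Y(\Omega)$ lies over the generic point of $Y$, no nonzero character of $\TT_Y$ kills $\theta(b,\ep)$.
\item[(ii)] For $w\in\tilde Y(k)$, the smallest subtorus through which $\hat Y_w\to\hat\calA_w=\TT_g$ factors is $\TT_Y$.
\end{itemize}
For (ii), note that a character which kills $\hat Y_w$ kills the quotient of any two points of $\hat Y_w$. So the coefficients above vanish in the completed local ring at $w$, and hence identically.

We now fix a component $\tilde X$ for $Y=X$, with Galois group $\Gamma\subseteq\GL_g(\ZZ_p)$, and put $\Lambda=\Lambda_X$ and $\TT=\TT_X$. By (ii) and (N), the map $\ep\mapsto\theta(b,\ep)\in\TT$ has invertible Jacobian at every $k$-point of $\tilde X$. So $\Lambda$ has rank $\dim X$, and \emph{$\TT(I)$ acts simply transitively on the non-empty fibers of $\tilde X(R)\to\tilde X(R/I)$}. For a subvariety $Y\subseteq X$, we always choose $\tilde Y$ inside $\tilde X$. Then $\Lambda_Y\subseteq\Lambda$, and the Galois group $\Gamma_Y\subseteq \Gamma$ of $\tilde Y$ preserves $\Lambda_Y$.

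\subsection{$p$-adic monodromy}\label{S:p-adic}
Consider an ordinary abelian scheme over a smooth connected variety $Y$, and a point $w\in Y(k)$. Its first crystalline cohomology is an overconvergent isocrystal. Let $H(Y)$ be its monodromy group at $w$, and let $P(Y)\subseteq H(Y)$ be that of the underlying convergent isocrystal. These are algebraic groups over $\breve\QQ_p=W(k)[1/p]$. We use the following results.
\begin{itemize}
\item[(a)] The identity component $H(Y)^\circ$ is semisimple, and has the same dimension as the geometric $\ell$-adic monodromy group \cite{DAddezio1}.
\item[(b)] $P(Y)$ is the stabilizer of the slope filtration in $H(Y)$, and is a parabolic subgroup \cite[Theorem~1.1.1]{DAddezio2}.
\item[(c)] The group through which $P(Y)$ acts on the unit-root part is the Zariski closure of the image of $\pi_1(Y)$ acting on the dual of $T_pA_w$ \cite{Crew}.
\item[(d)] The monodromy group of the restriction of the isocrystal to $\hat Y_w$ is the unipotent radical $U(Y)$ of $P(Y)$ \cite[Theorem~II]{DvH}; see also \cite{Chai}.
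\item[(e)] $P(X)^\circ$ is the parabolic subgroup of $G^{\der}$ attached to the ordinary Newton cocharacter, so that $\dim U(X)=\dim X$ \cite[Corollary~3.3.3]{vH}. In the Siegel case this follows at once from (a) and (b).
\end{itemize}

\begin{prop}\label{P:p-adic}
Let $B\subseteq X$ be a smooth connected locally closed subvariety.
\begin{enumerate}
\item If the generic point of $B$ has big monodromy, then $\Lambda_B=\Lambda$.
\item Let $C$ be a variety and $z=(c,b,y)\in(C\times\tilde B\times\tilde X)(\Omega)$. Assume that $b$ lies over the generic point of $B$, and that $y$ has big monodromy and is not algebraic over $k(b)$. Let $\Gamma_z\subseteq\Gamma_B\times\Gamma$ be the stabilizer of $\Loc(z)$. Then the Zariski closure of the image of $\Gamma_z$ in $\GL(\Lambda_{B,\QQ})\times\GL(\Lambda_\QQ)$ has a geometric point $(1,h_0)$ such that $1-h_0$ is invertible.
\end{enumerate}
\end{prop}
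\begin{proof}
Let $Y\subseteq X$ be smooth and connected. Over the Serre--Tate torus, the two graded pieces of the slope filtration are constant, and the connection maps one to the other by the matrix of logarithmic differentials of the Serre--Tate coordinates \cite[\S 4]{Katz}. Over the subtorus $\TT_Y$, this matrix takes values in $\Lambda_Y$. So (d) and \S\ref{S:torus}(ii) give
\[
\Lie U(Y)\subseteq\Lambda_Y\otimes\breve\QQ_p .
\]
For $Y=X$, this is an equality by (e). By (c), the adjoint action of $P(X)$ on $\Lie U(X)=\Lambda\otimes\breve\QQ_p$ has as image the Zariski closure of $\Gamma$. Since $P(X)$ is parabolic, $P(X)^\circ$ has a cocharacter whose weights on $\Lie U(X)$ are all positive. A general value of it is an element $h_0$ without eigenvalue $1$.

(1) By (a) we have $H(B)^\circ=H(X)^\circ$, and so $U(B)=U(X)$ by (b). Hence $\Lambda_B=\Lambda$.

(2) Let $Y$ be a smooth dense open subset of the image of $\Loc(z)$ in $C\times B\times X$, equipped with the product of the two abelian schemes. Over $Y$, the scheme $\Loc(z)$ is a connected component of a $\Gamma_B\times\Gamma$-torsor, and $\Gamma_z$ is the image of $\pi_1(Y)$. Apply Proposition~\ref{P:l-adic} with $\Omega_0=\overline{k(b)}$. It shows that the dimension of the $\ell$-adic monodromy group of $Y$ is the sum of those of $B$ and $X$. By (a), the subgroup $H(Y)$ of $H(B)\times H(X)$ has finite index. By (b), $P(Y)$ contains $1\times P(X)^\circ$, and we conclude by (c).
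\end{proof}

\section{Infinitesimal motions attached to isogenies}

\subsection{Stable subvarieties}\label{S:stable}
Let $B\subseteq X$ be a smooth connected affine locally closed subvariety of dimension $s\geq 1$, with \'etale coordinates $t_1,\dots,t_s$. We have $\Lambda_B\neq 0$ by \S\ref{S:torus}(ii). The map $\theta$ of \eqref{E:theta} satisfies
\begin{equation}\label{E:cocycle}
\theta(b+\ep,-\ep)=\theta(b,\ep)^{-1},\qquad \theta(hb,\ep)=h\theta(b,\ep)\quad\textrm{for }h\in\Gamma_B.
\end{equation}
Let $C$ be an auxiliary variety, possibly a point. A homomorphism $u\in\Hom(\Lambda_B,\Lambda)$ gives a homomorphism $\TT_B\to\TT$, and hence a \emph{motion} of $C\times\tilde B\times\tilde X$, defined on test rings by
\[
D_u^\ep(c,b,y)=\big(c,\;b+\ep,\;u\theta(b,\ep)\cdot y\big).
\]
An integral closed subscheme $Z$ is \emph{$u$-stable} if every $D^\ep_u$ preserves $Z(R)$, for every test ring $(R,I)$. Likewise, for a subtorus $\SSS\subseteq\TT$, we say that $Z$ is \emph{$\SSS$-stable} if $Z(R)$ is preserved by the action of $\SSS(I)$ on the last factor.

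These operations preserve every open subscheme. On an affine open subscheme with ring $\mathcal O$, the motion is given by a ring homomorphism $D_u\colon\mathcal O\to\mathcal O[[\ep]]$. Stability means that, for $f$ in the ideal of $Z$, all coefficients of $D_uf$ are in this ideal. Therefore \emph{$\Loc(z)$ is $u$-stable as soon as it contains the $\Omega[[\ep]]$-point $D^\ep_u(z)$}, and similarly for $\SSS$-stability. Note also that
\begin{equation}\label{E:continuity}
u\equiv u'\bmod p^m\quad\Longrightarrow\quad D_u\equiv D_{u'}\bmod(\ep_1^{p^m},\dots,\ep_s^{p^m}),
\end{equation}
because $\theta(b,\ep)$ is killed by $p^m$ modulo this ideal.

\subsection{The linear map of an isogeny}
In the rest of this section, $K$ is an algebraic closure of $k(B)$. Let $b,y\in\tilde X(K)$, and let $\varphi\colon A_b\to A_y$ be a quasi-isogeny. It need not respect the polarizations. Let $M$ and $M'$ in $\GL_g(\QQ_p)$ be the matrices on $T_p$ of $\varphi$ and of its adjoint $A_y\to A_b$ with respect to the polarizations. We define an automorphism of $\mathrm M_g(\QQ_p)$ by
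\[
u_\varphi(S)={}^tM^{-1}SM'.
\]
It does not change when $\varphi$ is multiplied by an integer, and $u_{\psi\varphi}=u_\psi u_\varphi$.

\begin{lemma}\label{L:isogeny}
Assume that $b\in\tilde B(K)$ lies over the generic point of $B$.
\begin{enumerate}
\item We have $u_\varphi(\Lambda_{B,\QQ})\subseteq\Lambda_\QQ$. If $y\in\tilde B(K)$, then $u_\varphi(\Lambda_{B,\QQ})=\Lambda_{B,\QQ}$.
\item If $u_\varphi(\Lambda_B)\subseteq\Lambda$, then $\Loc(b,y)\subseteq\tilde B\times\tilde X$ is $u_\varphi$-stable.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\varphi$ is an isogeny. Write $t_i$ for $t_i(b)\in K$. For $r$ large, $b$, $y$ and $\varphi$ are defined over the separable closure $L\subseteq K$ of $k(t_1^{1/p^r},\dots,t_s^{1/p^r})$. The substitution $t_i^{1/p^r}\mapsto t_i^{1/p^r}+\delta_i$ extends uniquely to a $k$-algebra homomorphism $\partial\colon L\to L[[\delta]]$ which is the identity modulo $\delta$. Put $\ep_i=\delta_i^{p^r}$. Then
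\[
\partial b=b+\ep=\theta(b,\ep)\cdot b,\qquad \partial y=\zeta\cdot y
\]
for a unique point $\zeta$ of $\TT$. It lies in $\TT_B$ if $y\in\tilde B(K)$.

Over $K[[\delta]]$, the abelian schemes $A_{\partial b}$ and $A_{\partial y}$ are deformations of $A_b$ and $A_y$ with Serre--Tate parameters $\theta(b,\ep)$ and $\zeta$, and the isogeny $\partial\varphi$ lifts $\varphi$. By \cite[Theorem~2.1]{Katz}, this implies
\[
\zeta(M\alpha,\beta)=\theta(b,\ep)(\alpha,M'\beta)\qquad\textrm{for all }\alpha,\beta\in\ZZ_p^g.
\]
The $\ZZ_p$-module $\mathcal U$ of principal units of $K[[\delta]]$ is torsion free, and the relation reads $\zeta=u_\varphi\theta(b,\ep)$ in $\mathrm M_g(\QQ_p)\otimes_{\ZZ_p}\mathcal U$.

If a linear form $\chi$ on $\mathrm M_g(\QQ_p)$ vanishes on $\Lambda$, then $\chi\circ u_\varphi$ kills $\theta(b,\ep)$. By \S\ref{S:torus}(i), it vanishes on $\Lambda_B$. This gives the first part of (1). The second part follows in the same way, since $u_\varphi$ is injective.

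In the situation of (2), we get $\partial(b,y)=D^\ep_{u_\varphi}(b,y)$. The left hand side is a point of $\Loc(b,y)$. As $K[[\ep]]\to K[[\delta]]$ is injective, $\Loc(b,y)$ is $u_\varphi$-stable.
\end{proof}

\begin{construction}\label{C:rescaling}
We now rescale the maps $u_\varphi$ by the Frobenius. Enlarge $q$ so that $B$ is defined over $\FF_q$, and let $x\in B(K)$ be the tautological point. For each $e\in\ZZ$, choose a lift $b_e\in\tilde B(K)$ of $\Fr^e(x)$, and let $\pi_e\colon A_{b_0}\to A_{b_e}$ be the Frobenius quasi-isogeny. For $\pi_e$, we have $M\in\GL_g(\ZZ_p)$ and $M'=q^eM^{-1}$. So $q^{-e}u_{\pi_e}$ is an automorphism of $\mathrm M_g(\ZZ_p)$, and Lemma~\ref{L:isogeny}(1) gives $u_{\pi_e}(\Lambda_B)=q^e\Lambda_B$.

For each $y\in\Isog(x)$, choose a lift of $y$ to $\tilde X$ and a quasi-isogeny $\varphi\colon A_{b_0}\to A_y$. Let $e(y)$ be the largest integer such that $u_\varphi(\Lambda_B)\subseteq q^{e(y)}\Lambda$, and let $u_y$ be the restriction of $u_\varphi u_{\pi_{e(y)}}^{-1}$ to $\Lambda_B$. Then
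\[
u_y\in\Hom(\Lambda_B,\Lambda)\smallsetminus q\Hom(\Lambda_B,\Lambda).
\]
By Lemma~\ref{L:isogeny}(2), we have the following properties.
\begin{itemize}
\item[(i)] $\Loc(b_{e(y)},y)$ is $u_y$-stable.
\item[(ii)] If $e(y)\geq0$, then $\Loc(b_0,y)$ is stable for an element of $q^{e(y)}\Hom(\Lambda_B,\Lambda)$.
\end{itemize}
\end{construction}

\section{Limits of isogenous points}

The main input for this section is the theorem below, whose proof occupies Section 5. The notation is that of \S\ref{S:stable}.

\begin{theorem}\label{T:key}
Let $z=(c,b,y)\in(C\times\tilde B\times\tilde X)(\Omega)$. Assume that $b$ lies over the generic point of $B$, and that $y$ has big monodromy and is not algebraic over $k(b)$. If $\Loc(z)$ is $u$-stable for some $u\neq0$, then $y$ is generic in $X$ over $k(c,b)$.
\end{theorem}

\subsection{Ultrafilter limits}\label{S:limits}
Let $x\in X(K)\smallsetminus X(k)$. By Lemma~\ref{L:descent}, all points of $\Isog(x)$ are algebraic over $k(x)$. So in proving Theorem~\ref{T:main} we may assume that $K=\overline{k(x)}$. Let $B$ be a smooth affine open subset of $\Loc(x)$ with \'etale coordinates, and apply Construction~\ref{C:rescaling}.

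Let $\gothU$ be an ultrafilter on the set $\Isog(x)$. We say that a property holds for \emph{almost all} $y$ if it holds on a member of $\gothU$. Let $\Omega$ be the ultrapower of $K$ along $\gothU$. It is an algebraically closed field containing $K$. Each scheme we consider has a finite affine covering, so a family of its $K$-points indexed by $\Isog(x)$ defines an $\Omega$-point. A function vanishes at this point if and only if it vanishes at almost all members of the family. We write $\mathbf y$ and $\mathbf b$ for the points defined by the families $(y)_y$ and $(b_{e(y)})_y$. The point $\mathbf b$ lies over the generic point of $B$.

By compactness, the maps $u_y$ converge along $\gothU$ to a \emph{nonzero} $u\in\Hom(\Lambda_B,\Lambda)$. The integers $e(y)$ are either constant for almost all $y$, or tend to $+\infty$ or to $-\infty$.

\begin{lemma}\label{L:limit}
\begin{enumerate}
\item $\Loc(\mathbf b,\mathbf y)$ is $u$-stable.
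\item If $e(y)\to-\infty$, then $\Loc(x,\mathbf b,\mathbf y)\subseteq C\times\tilde B\times\tilde X$ is $u$-stable, where $C=B$. In particular, $\mathbf b$ is generic in $B$ over $K$.
\item If $e(y)\to+\infty$, then $k(\mathbf y)$ and $K$ are algebraically independent over $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $f$ be a function vanishing at $(\mathbf b,\mathbf y)$, and fix $m$. For almost all $y$, the function $f$ vanishes at $(b_{e(y)},y)$ and $u_y\equiv u\bmod p^m$. By Construction~\ref{C:rescaling}(i) and \eqref{E:continuity}, the coefficients of $D_uf$ of degree less than $p^m$ vanish at these points. So they vanish at $(\mathbf b,\mathbf y)$.

(2) For $e=e(y)<0$, we have $x=\Fr^{-e}(b_e)$ in $B$. So $\Loc(x,b_e,y)$ contains the point
\[
\big(\Fr^{-e}(b_e+\ep),\;b_e+\ep,\;u_y\theta(b_e,\ep)\cdot y\big).
\]
Its first coordinate is congruent to $x$ modulo the $q^{-e}$-th powers of the $\ep_i$. We conclude as in (1). The last assertion holds because $\Loc(x,\mathbf b)$ contains $(x,\mathbf b+\ep)$.

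(3) By Construction~\ref{C:rescaling}(ii) and the argument for (1), $\Loc(b_0,\mathbf y)$ is $0$-stable. So it contains $(b_0+\ep,\mathbf y)$, and $x$ is generic in $B$ over $k(\mathbf y)$.
\end{proof}

\begin{theorem}\label{T:limit}
If $\mathbf y$ has big monodromy, then either almost all $y$ lie in one Frobenius orbit, or $\mathbf y$ is generic in $X$ over $K$.
\end{theorem}
\begin{proof}
Suppose first that $\mathbf y$ is algebraic over $k(\mathbf b)$. Then the image $W$ of $\Loc(\mathbf b,\mathbf y)$ in $B\times X$ is generically finite over $B$, and it contains $(\Fr^{e(y)}(x),y)$ for almost all $y$. Choose $m$ such that $W$ is defined over $\FF_{q^m}$, and $e_0$ such that $e(y)\equiv e_0\bmod m$ for almost all $y$. Since $\Fr^m$ is a bijection of $W(K)$, we get
\[
\big(\Fr^{e_0}(x),\;\Fr^{e_0-e(y)}(y)\big)\in W(K)\qquad\textrm{for almost all }y.
\]
The fiber of $W$ over $\Fr^{e_0}(x)$ is finite. So almost all $y$ lie in one Frobenius orbit.

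Suppose now that $\mathbf y$ is not algebraic over $k(\mathbf b)$. By Lemma~\ref{L:limit}(1) and Theorem~\ref{T:key}, the point $\mathbf y$ is generic in $X$ over $k(\mathbf b)$. There are three cases.
\begin{itemize}
\item If $e(y)$ is constant for almost all $y$, then $K$ is algebraic over $k(\mathbf b)$, and we are done.
\item If $e(y)\to+\infty$, we conclude by Lemma~\ref{L:limit}(3), since $\mathbf y$ is generic over $k$.
\item If $e(y)\to-\infty$, we apply Theorem~\ref{T:key} to $(x,\mathbf b,\mathbf y)$, as allowed by Lemma~\ref{L:limit}(2). \qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
(1) Choose an ultrafilter $\gothU$ containing $V'\cap\Isog(x)$ for every non-empty open subset $V'\subseteq V$. Then $\mathbf y$ is generic in $V$ over $K$, and has big monodromy. By Theorem~\ref{T:limit}, either $V=X_K$, or almost all $y$ lie in one Frobenius orbit. In the latter case, we replace $q$ by a power and $x$ by a suitable point of this orbit. We may then assume that $B$ is defined over $\FF_q$ and that almost all $y$ are of the form $\Fr^e(x)$. For such $y$, we take the lift $b_e$ and $\varphi=\pi_e$ in Construction~\ref{C:rescaling}, so that $e(y)=e$ and $\mathbf y=\mathbf b$. If $e(y)$ is constant for almost all $y$, then $V$ is a point. Otherwise, Lemma~\ref{L:limit}(2) or (3) shows that $\mathbf y$ is generic in $B$ over $K$, that is, $V=\Loc(x)_K$.

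(2) Suppose that a proper closed subset $V$ meets infinitely many Frobenius orbits in $\Isog(x)$. Pick one point of $V$ from each of them, and take a non-principal ultrafilter on the resulting set. Almost all $y$ lie on $\Loc(\mathbf y)$ and have big monodromy, so $\mathbf y$ has big monodromy. Since $\mathbf y\in V(\Omega)$, both alternatives of Theorem~\ref{T:limit} fail, which is absurd. \qed

\subsection{Proof of the corollaries}
For $g\geq4$, the closure of the Torelli locus has dimension $3g-3<g(g+1)/2$. So Corollary~\ref{C:Jacobians} follows from Theorem~\ref{T:main}(2) and the Torelli theorem.

For Corollary~\ref{C:partial Frobenius}, it is enough by Theorem~\ref{T:main}(2) to show that the points $\Phi^n(x)$ lie in distinct Frobenius orbits. If not, after replacing $x$ by an iterate we have $\Phi^n(x)=\Fr^e(x)$ with $n>0$. Composing the isogeny $A_x\to A_{\Phi^n(x)}$ with the inverse of the Frobenius quasi-isogeny gives an element $\gamma\in\End(A_x)\otimes\QQ$. This algebra equals $F$, because $x$ has big monodromy. Both maps are isomorphisms on $T_p$, so $\gamma$ is a unit at every $\gothp\,|\,p$. On the other hand, $\gamma$ has degree $(p^{na_\gothp}/q^e)^{[F_\gothp:\QQ_p]}$ on $A_x[\gothp^\infty]$. Hence all the $a_\gothp$ are equal, contrary to our assumption. \qed

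\section{Stable subvarieties and subtori}

It remains to prove Theorem~\ref{T:key}. We begin with a lemma on the subgroup generated by a formal family of points of $\TT$. We write $\Omega[[\SSS]]$ for the ring of functions on a formal torus $\SSS$ over $\Omega$.

\begin{lemma}\label{L:generation}
Let $\zeta(\ep)$ be a point of $\TT$ over a power series ring $\Omega[[\ep]]$ in finitely many variables. Let $N$ be the group of characters that kill $\zeta(\ep)$, and let $\SSS\subseteq\TT$ be the subtorus cut out by $N$. If $f\in\Omega[[\TT]]$ vanishes at $\zeta(\ep^{(1)})\cdots\zeta(\ep^{(r)})$ for all $r\geq0$, where the $\ep^{(i)}$ are independent sets of variables, then $f$ vanishes on $\SSS$.
\end{lemma}
\begin{proof}
Let $\Lambda^*$ be the character group of $\TT$, and put $R_m=\Omega[[\ep]]/(\ep_i^{p^m})_i$. The image $\zeta_m$ of $\zeta$ in $R_m$ is a point of $\TT[p^m]$, whose ring of functions is the group algebra $\Omega[\Lambda^*/p^m]$. Write the image of $f$ there as $\sum_\chi a_\chi\chi$. By assumption,
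\[
\sum_\chi a_\chi\,\chi(\zeta_m)^{\otimes r}=0\quad\textrm{in }R_m^{\otimes r},\qquad\textrm{for all }r\geq0.
\]
So $\sum_\chi a_\chi\, Q(\chi(\zeta_m))=0$ for every polynomial function $Q$ on the vector space $R_m$. By interpolation, the sum of the $a_\chi$ over each fiber of $\chi\mapsto\chi(\zeta_m)$ is zero. In other words, $f$ maps to zero in $\Omega[\Lambda^*/N_m]$, where $N_m$ is the group of characters that kill $\zeta_m$.

The $N_m$ form a decreasing sequence of compact groups with intersection $N$. So for each $j$, we have $N_m\subseteq N+p^j\Lambda^*$ when $m$ is large. Thus $f$ vanishes on $\SSS[p^j]$ for every $j$.
\end{proof}

\begin{prop}\label{P:subtorus}
Under the assumptions of Theorem~\ref{T:key}, $\Loc(z)$ is $\SSS$-stable for a subtorus $\SSS\subseteq\TT$ with $\dim\SSS\geq\rank(u)$.
\end{prop}
\begin{proof}
Put $Z=\Loc(z)$, and let $(h,h')$ be an element of its stabilizer $\Gamma_z\subseteq\Gamma_B\times\Gamma$. By \eqref{E:cocycle}, conjugation by $(h,h')$ carries $D_u^\ep$ to $D^\ep_{u'}$ with $u'=h'uh^{-1}$. So $Z$ is also $u'$-stable. Again by \eqref{E:cocycle}, for every point $(c_1,b_1,y_1)$ over a test ring,
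\begin{equation}\label{E:difference}
D_{u'}^{-\ep}D_u^{\ep}(c_1,b_1,y_1)=\big(c_1,\;b_1,\;(u-u')\theta(b_1,\ep)\cdot y_1\big).
\end{equation}
Let $E\subseteq\Lambda_\QQ$ be the subspace spanned by the images of the maps $u-h'uh^{-1}$ for $(h,h')\in\Gamma_z$, and let $\SSS$ be the subtorus corresponding to $E\cap\Lambda$. Choose finitely many of these maps $v_1,\dots,v_n$ whose images span $E$, and put
\[
\zeta=\prod_{i=1}^nv_i\theta(b,\ep^{[i]}),
\]
where the $\ep^{[i]}$ are independent sets of variables. By \S\ref{S:torus}(i), a character kills $\zeta$ if and only if it vanishes on $E$. The operation \eqref{E:difference} fixes the first two coordinates. Applying it repeatedly, we find that $Z$ contains $(c,b,\zeta^{(1)}\cdots\zeta^{(r)}\cdot y)$ for any number of independent copies $\zeta^{(j)}$ of $\zeta$. For $f$ in the ideal of $Z$, Lemma~\ref{L:generation} now shows that the function $\sigma\mapsto f(c,b,\sigma\cdot y)$ vanishes on $\SSS$. So $Z$ is $\SSS$-stable.

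The condition that $u-h'uh^{-1}$ has image in $E$ is Zariski closed in $(h,h')$. It therefore holds, after extending scalars, for the point $(1,h_0)$ of Proposition~\ref{P:p-adic}(2). Since $1-h_0$ is invertible, we get $\dim E\geq\rank\big((1-h_0)u\big)=\rank(u)$.
\end{proof}

\begin{prop}\label{P:dense orbit}
Let $y\in\tilde X(\Omega)$ have big monodromy, and let $\SSS\subseteq\TT$ be a nontrivial subtorus. Then the formal orbit $\SSS\cdot y$ is Zariski dense in $X_\Omega$.
\end{prop}
\begin{proof}
Let $\sigma$ be the universal point of $\SSS$. The assertion is that, for an affine open neighborhood $X'\subseteq X$ of $y$, evaluation at $\sigma\cdot y$ is an injective map $\mathcal O(X')\otimes_k\Omega\to\Omega[[\SSS]]$. This property is preserved by extension of $\Omega$, so we may assume that $\Omega=\overline{k(y)}$.

Let $B'$ be a smooth affine open subset, with \'etale coordinates, of the closure of $y$ in $X$. Let $\tilde B'\subseteq\tilde X$ be the component containing $y$, and let $\theta'$ be the corresponding map \eqref{E:theta}. By Proposition~\ref{P:p-adic}(1), we have $\Lambda_{B'}=\Lambda$. We regard $y'=\sigma\cdot y$ as a point of $\tilde X$ with values in an algebraic closure of the fraction field of $\Omega[[\SSS]]$, and check that Proposition~\ref{P:subtorus} applies to $(y,y')\in\tilde B'\times\tilde X$ with $u=\mathrm{id}_\Lambda$.

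The point $y'$ specializes to $y$, so it has big monodromy. It is not defined over $\Omega$, because $\SSS$ is nontrivial and acts freely. Finally, let $f$ be a function with $f(y,\sigma\cdot y)=0$. This is an identity in $k(\tilde B')[[\SSS]]$. Applying to its coefficients the homomorphism $k(\tilde B')\to k(\tilde B')[[\ep]]$ given by the point $y+\ep$, we get
\[
0=f\big(y+\ep,\;\sigma\cdot(y+\ep)\big)=f\big(y+\ep,\;\theta'(y,\ep)\cdot(\sigma\cdot y)\big),
\]
since $\TT$ is commutative. So $\Loc(y,y')$ is $\mathrm{id}_\Lambda$-stable.

By Proposition~\ref{P:subtorus}, $\Loc(y,y')$ is stable under the whole torus $\TT$. Its fiber over $y$ then contains the full formal neighborhood of $y'$. Hence $y'$ is generic in $X$ over $k(y)$, and so over $\Omega$. This is the required injectivity.
\end{proof}

\subsection{End of the proof of Theorem~\ref{T:key}}
Since $u\neq0$, Proposition~\ref{P:subtorus} shows that $\Loc(z)$ is stable under a nontrivial subtorus $\SSS$. So every closed subset of $X$ that is defined over $k(c,b)$ and contains $y$ also contains $\SSS\cdot y$. By Proposition~\ref{P:dense orbit}, it is all of $X$. \qed

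\appendix

\section{The action of the Serre--Tate torus}

We prove Proposition~\ref{P:action}. The argument is that of \cite[\S 2]{Katz}, written over a general base.

\subsection{Kummer extensions}\label{S:Kummer}
Let $(R,I)$ be a test ring, and choose $j$ such that $p^j$ kills $1+I$. For $\zeta\in1+I$, let $E_\zeta$ be the pushout of
\[
0\to\ZZ\to\ZZ[1/p]\to\QQ_p/\ZZ_p\to0
\]
along the map $\ZZ\to\mu_{p^\infty}$ sending $1$ to $\zeta$. It is an extension of $\QQ_p/\ZZ_p$ by $\mu_{p^\infty}$ over $R$ with a splitting modulo $I$, and $\zeta\mapsto E_\zeta$ takes products to Baer sums.

Conversely, let $E$ be such an extension, with splitting $s$ modulo $I$. The map $E(R)\to E(R/I)$ is surjective by formal smoothness, and its kernel is $1+I$. For $a\in\ZZ[1/p]$, lift $s(p^{-j}a)$ to $E(R)$ and multiply by $p^j$. The result does not depend on the lift, and defines the unique homomorphism $\ZZ[1/p]\to E(R)$ lifting $s$. It sends $1$ to an element $\zeta\in1+I$, and identifies $E$ with $E_\zeta$. So these extensions are classified by $1+I$. In the same way, the extensions of $(\QQ_p/\ZZ_p)^g$ by $\mu_{p^\infty}^g$ with a splitting modulo $I$ are classified by $\mathrm M_g(1+I)$.

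\subsection{Proof of Proposition~\ref{P:action}}
Let $y\in\Ig(R)$. The trivialization of $T_pA_y$ and the polarization present $A_y[p^\infty]$ as an extension of $(\QQ_p/\ZZ_p)^g$ by $\mu_{p^\infty}^g$. \'Etale and multiplicative $p$-divisible groups deform uniquely. So, by the Serre--Tate theorem \cite[Theorem~1.2.1]{Katz}, the deformations to $R$ of the abelian scheme $A_y\bmod I$ correspond to the extensions that lift the given one modulo $I$. By \S\ref{S:Kummer}, these are the Baer sums of $A_y[p^\infty]$ with $E_\zeta$, for a unique $\zeta\in\mathrm M_g(1+I)$.

Cartier duality is additive, and takes $E_\zeta$ to the extension attached to the transpose of $\zeta$. It is enough to check this for the universal $\zeta$ over $k$, where it is part of \cite[Theorem~2.1]{Katz}. So the polarization lifts if and only if $\zeta$ is symmetric. The level structure and the trivialization of $T_p$ lift uniquely. This defines the simply transitive action of $\TT_g(I)$, which is functorial and equivariant by construction. Finally, over an algebraically closed field the extension $A_y[p^\infty]$ splits. So for $y\in\Ig(\Omega)$, the point $\zeta\cdot y$ has $p$-divisible group $E_\zeta$, and its Serre--Tate parameter is $\zeta$. \qed

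\end{document}
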